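\documentclass[10pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\thesection}{\Roman{section}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\ve}{\vec{e}}
\newcommand{\vn}{\vec{n}}
\newcommand{\vt}{\vec{t}}
\newcommand{\vv}{\vec{v}}
\newcommand{\vnu}{\vec{\nu}}
\newcommand{\vxi}{\vec{\xi}}
\newcommand{\vU}{\vec{U}}
\newcommand{\vW}{\vec{W}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
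\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Ends and Rigidity of Soap Films\\ in Flat and Asymptotically Flat Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:} {\it We study complete minimal surfaces which are allowed the singularities of soap films. We prove that a stable stationary integral 2-varifold in $\R^3$ whose area grows more slowly than that of two planes is a plane, a $Y$-cone, or a tetrahedral cone. In particular, every entire Almgren minimal set in $\R^3$ is a cone, which answers a question of David. We also find the asymptotic behavior of the end of such a surface in an asymptotically flat space. From it we deduce that an asymptotically flat metric on $\R^3$ with nonnegative scalar curvature carries an Almgren minimal set only if it is flat.}

\section{Introduction}

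\subsection{Setting and Main Results}

Let $h$ be a smooth Riemannian metric on $\R^3$ which is asymptotically flat, in the sense that
\be\label{AF}
h_{ij}(p)=\delta_{ij}+b_{ij}(p)\,,\qquad |\nabla^kb|(p)=\text{O}(|p|^{-\tau-k})\quad\text{for all }k\ge0\,,
\ee
for some $0<\tau<1$. Faster decay is allowed, and so is the Euclidean case $b=0$.

Bernard and Rivi\`ere \cite{BR} described the ends of smooth minimal and Willmore surfaces of finite total curvature in such spaces. A main use of such descriptions is to prove rigidity theorems, as in \cite{SY, Car, CCE}. A smooth embedded end has a plane as its tangent cone at infinity. For a soap film, Plateau's laws allow two further cones, and even in flat space the rigidity question has remained open for one of them. This paper treats all three.

By a {\it Plateau cone} we mean a plane, the union $\bY$ of three half-planes meeting at $120^\circ$, or the cone $\bT$ over the edges of a regular tetrahedron centered at the origin, up to a rigid motion. The cone $\bT$ consists of six sectors of angle $\ell=\arccos(-1/3)$, and its complement has four {\it chambers}. The densities of the three cones are
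\[
1\,,\qquad 3/2\,,\qquad \Theta_{\bT}=3\ell/\pi\approx1.82\,.
\]
A point at which a tangent cone is congruent to $\bT$ is called {\it tetrahedral}.

A {\it film} is an integral 2-varifold $V$ which is stationary for $h$, has unbounded support $E$, and satisfies $\|V\|(B_r)=\text{O}(r^2)$ as $r\to\infty$. It is {\it stable} if the second variation of its area is nonnegative along every smooth compactly supported vector field on $\R^3$. We assume nothing about its orientability, topology, or total curvature.

A {\it minimal set}, in the sense of Almgren \cite{Alm}, is a nonempty closed set $E$ of locally finite area, equal to the support of its area measure, such that
\be\label{almgren}
\Hs^2_h(E\cap B)\le\Hs^2_h\big(\phi(E\cap B)\big)
\ee
for every closed ball $B$ and every Lipschitz map $\phi$ which sends $B$ into itself and is the identity outside $B$. Taylor \cite{Tay} proved that the Plateau cones are exactly the Euclidean minimal sets which are cones, and that they are the local models of all minimal sets. Standard arguments give a first description at infinity.

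\begin{Prop}\label{cones}
(i) For every film, the limit $\Theta(V)=\lim_{r\to\infty}\|V\|(B_r)/\pi r^2$ exists. If $\Theta(V)<2$, every blow-down of $V$ is a Plateau cone of multiplicity one and of density $\Theta(V)$, and the convergence is smooth away from the origin.\\
(ii) Every minimal set is a stable film with $\Theta\le\Theta_{\bT}<2$.
\end{Prop}

Our first theorem extends to films the description of embedded ends given in \cite{BR}.

\begin{Th}\label{ends}
Let $V$ be a film with $\Theta(V)<2$. Then its blow-down $\bC$ is unique. Outside a compact set, $E$ consists of one smooth sheet for each face of $\bC$. For every $\gamma<\tau$, each sheet is the graph over the plane of that face of a function $u$ with
\[
|u|+|p||\nabla u|+|p|^2|\nabla^2u|=\text{\rm O}(|p|^{1-\gamma})\,,
\]
and the curves along which the sheets meet lie within $\text{\rm O}(|p|^{1-\gamma})$ of the singular rays of $\bC$.
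\end{Th}

In flat space, the monotonicity formula shows that a film is a cone once it contains a point of density $\Theta(V)$. When the blow-down is a plane or $\bY$, such a point is easy to find. When it is $\bT$, four triple curves come in from infinity, and topology does not force them to meet: they may join in pairs around a core with handles. Our main theorem excludes this.

\begin{Th}\label{bern}
A stable film in Euclidean $\R^3$ with $\Theta(V)<2$ is a Plateau cone of multiplicity one.
\end{Th}

\begin{Co}\label{david}
Every minimal set in Euclidean $\R^3$ is a plane, a $\bY$, or a $\bT$.
\end{Co}

David \cite{Dav} proved this statement for Mumford--Shah minimal sets, whose definition involves a separation condition, and left the case of Almgren minimal sets open. Liang \cite{Lia} ruled out the counterexample which had been proposed, and showed that any other would have a more complicated topology. To our knowledge the question has been open since. On the side of stability, Wang \cite{Wan} proves that stable Plateau surfaces of quadratic area growth are flat under an orientability assumption. No such assumption is available for a general minimal set. For smooth one-sided surfaces, the corresponding theorem is due to Ros \cite{Ros}.

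\begin{Rm}
The bound $\Theta(V)<2$ is sharp. Consider the planar network formed by one segment and four half-lines meeting at $120^\circ$. Its product with $\R$ is a stable film with $\Theta=2$, and it is not a cone.
\end{Rm}

Theorem \ref{bern} has a local consequence: a tetrahedral point cannot be perturbed away. The existence of a point of the right density is the hypothesis under which regularity near $\bT$ is obtained in \cite{CES}.

\begin{Co}\label{holes}
Let $h_k$ be metrics on $B_1$ converging smoothly to the Euclidean metric. Let $V_k$ be integral 2-varifolds, stationary and stable for $h_k$, which converge to $\bT$ with multiplicity one. Then $V_k$ has a tetrahedral point for all large $k$.
\end{Co}

We return to curved metrics. When $\tau>1/2$ and the scalar curvature is integrable, the ADM mass $\mathfrak{m}$ of $h$ is defined. The rate in Theorem \ref{ends} is then good enough to detect it.

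\begin{Th}\label{mass}
Suppose that $\tau>1/2$ and that the scalar curvature of $h$ is integrable. If $(\R^3,h)$ contains a minimal set, then $\mathfrak{m}\le0$.
\end{Th}

By the positive mass theorem \cite{SY, Bar}, a metric as in Theorem \ref{mass} with nonnegative scalar curvature has $\mathfrak{m}\ge0$, with equality only if it is isometric to Euclidean space. Together with Corollary \ref{david}, this gives a complete classification.

\begin{Co}\label{schoen}
Suppose that $\tau>1/2$ and that the scalar curvature of $h$ is integrable and nonnegative. If $(\R^3,h)$ contains a minimal set $E$, then it is isometric to Euclidean space, and $E$ is a Plateau cone.
\end{Co}

For area-minimizing boundaries, flatness was conjectured by Schoen and proved by Chodosh and Eichmair \cite{CCE}, who allow general topology. Minimality cannot be weakened to stability here, by the examples of Carlotto and Schoen \cite{CS}.

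Finally, for minimal sets a topological argument gives a second proof of Corollary \ref{david}, and it works in every dimension. Minimal sets of dimension $n$ in an open subset of $\R^{n+1}$ are defined as in (\ref{almgren}).

\begin{Th}\label{high}
Let $n\ge2$ and $\bC=\bT\times\R^{n-2}$. Let $E_k$ be $n$-dimensional minimal sets in $B_4\subset\R^{n+1}$ which converge to $\bC$ as varifolds. Then for all large $k$ and almost every $y\in\R^{n-2}$ with $|y|<1/2$, the slice $\overline{B}{}^3_{1/2}\times\{y\}$ contains a point at which a tangent cone of $E_k$ is congruent to $\bC$. In particular, an entire minimal set which has $\bC$ as a blow-down is a translate of $\bC$.
\end{Th}

This is a ``no-holes'' property of the kind required in the regularity theory of Colombo, Edelen and Spolaor \cite{CES}, who verify it for sets carrying a cycle structure. We do not know whether Theorem \ref{high} holds under stability alone when $n\ge3$, nor whether stability can be dropped from Theorem \ref{bern}.

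\subsection{Reformulation of the Problem}

We recast Theorem \ref{bern} as the vanishing of a period at infinity. If there is no tetrahedral point, two chambers communicate, and the film carries a closed 1-form with a nonzero period around its end. We replace this form by a harmonic one, and turn the latter into three variations whose second variations add up to almost zero. Stability then forces these variations to be almost Jacobi fields. On the cone $\bT$, this is incompatible with a nonzero period.

Harmonic forms were used as test functions on smooth hypersurfaces by Ros \cite{Ros} and Savo \cite{Sav}, among others. We use a pointwise version of their identity, which is unaffected by singularities.

\subsubsection{Tangent cones at infinity: proof of Proposition \ref{cones}}

Let $\varphi$ be a smooth nonincreasing cut-off function, equal to $1$ near $0$. Testing stationarity with the field $\varphi(|p|/r)\,p$ and using (\ref{AF}) gives
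\[
\frac{d}{dr}\Big(r^{-2}\int\varphi(|p|/r)\,d\|V\|\Big)\ge-Cr^{-1-\tau}\,.
\]
The bracket is bounded, so it converges. Its limit is positive, by the lower area bound in the balls $B_{|p|/2}(p)$ with $p\in E$. Every blow-down is a stationary integral varifold \cite{All} for which the bracket is constant. It is therefore a cone, and its density does not depend on the sequence. Part (i) now follows from Lemma \ref{nets} and Proposition \ref{reg}.

For part (ii), and again later, we use a comparison lemma.

\begin{Lma}\label{transfer}
Let $E_k$ be $n$-dimensional minimal sets in $B_4\subset\R^{n+1}$ for metrics $h_k$ which are uniformly comparable to the Euclidean metric. Suppose that $E_k$ converges to a cone $\bC$ as a varifold, and to its support $Z$ in Hausdorff distance, and that $h_k\to\delta$ locally uniformly away from $0$. Let $\pi$ be a Lipschitz retraction onto $Z$ of a neighborhood of $Z\cap\overline{B}_3$. If $\psi_k:E_k\cap\overline{B}_2\to\overline{B}_3$ are Lipschitz maps equal to $\pi$ near $\partial B_2$, then
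\[
\|\bC\|(B_2)\le\liminf_{k\to\infty}\Hs^n_{h_k}\big(\psi_k(E_k\cap\overline{B}_2)\big)\,.
\]
\end{Lma}
\pf Fix a small $\eta>0$. On $E_k\cap(B_{2+\eta}\setminus B_2)$, interpolate linearly in $|p|$ between $\pi$ and the identity. Once $\sup_{E_k\cap B_3}|\pi(p)-p|\le\eta$, this map has a Lipschitz constant independent of $\eta$ and $k$. The image of that shell thus has measure at most $C\eta$ for large $k$. Together with $\psi_k$, and with the identity outside $B_{2+\eta}$, we obtain a Lipschitz map, which we extend to a deformation of $\overline{B}_3$. Apply minimality, then let $k\to\infty$ and $\eta\to0$. \eop

Let $E$ be a minimal set. It is rectifiable \cite{Alm}, and it is stationary and stable because diffeomorphisms are admissible in (\ref{almgren}). Projecting $E\cap B_r$ to $\partial B_r$ from a point outside $E$ gives quadratic area growth. It is unbounded, since otherwise it could be collapsed to a point.

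Let $\bC$ be a blow-down of $E$. Its support $Z$ is the cone over a finite geodesic net \cite{AA}, so a retraction $\pi$ as above exists. Given a deformation $\phi$ of $\overline{B}_1$, apply Lemma \ref{transfer} with $\psi_k=\phi\circ\pi$. This gives $\|\bC\|(B_2)\le\Hs^2(\phi(Z\cap B_2))$. Hence $\bC$ has multiplicity one and $Z$ is a minimal set. By Taylor's classification it is a Plateau cone, which proves (ii).

\subsubsection{The second variation and 1-forms}

In this paragraph the metric is Euclidean. Let $S$ be a plane with orthonormal frame $(\ve_1,\ve_2)$ and normal $\ve_3$. Expanding the Jacobian of $\text{id}+s\vW$ in $s$ shows that the second variation of a film is
\be\label{Q}
Q(\vW)=\int q_S(\vW)\,dV\,,\qquad q_S(\vW)=(\partial_1W_3)^2+(\partial_2W_3)^2+2\,(\partial_1W_1\,\partial_2W_2-\partial_1W_2\,\partial_2W_1)\,.
\ee
We also write $Q$ for the associated symmetric bilinear form. Set $\dv_S\vxi=\partial_1\xi_1+\partial_2\xi_2$ and $\curl_S\vxi=\partial_1\xi_2-\partial_2\xi_1$.

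\begin{Lma}\label{identity}
For every vector field $\vxi$, every plane $S$, and every orthonormal basis $(\ve_a)$ of $\R^3$,
\[
\sum_{a=1}^3q_S(\ve_a\times\vxi)=(\dv_S\vxi)^2+(\curl_S\vxi)^2\,.
\]
\end{Lma}
\pf The left-hand side is the trace of a quadratic form in $\ve$, so we may use the frame adapted to $S$. The three fields are $(0,-\xi_3,\xi_2)$, $(\xi_3,0,-\xi_1)$, and $(-\xi_2,\xi_1,0)$. Their contributions are
\[
(\partial_1\xi_2)^2+(\partial_2\xi_2)^2\,,\qquad(\partial_1\xi_1)^2+(\partial_2\xi_1)^2\,,\qquad2\,(\partial_1\xi_1\,\partial_2\xi_2-\partial_1\xi_2\,\partial_2\xi_1)\,,
\]
and these add up to the right-hand side. \eop

\subsubsection{Triple curves and chambers}

The topological input is the following observation.

\begin{Lma}\label{wedges}
Let $N\subset\R^{n+1}$ be open and $E\subset N$ relatively closed. Let $\sigma\subset E$ be an arc such that, near each of its points, $E$ consists of three sheets meeting along a common boundary which contains $\sigma$. Suppose that the three local wedges of $N\setminus E$ lie in the components $U^1,U^2,U^3$ of $N\setminus E$ at one end of $\sigma$, and in $U^1,U^2,U^4$ at the other end. Then $U^3=U^4$.
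\end{Lma}
\pf The unordered triple of components containing the three wedges, counted with repetition, is locally constant along $\sigma$. \eop

Any two singular rays of $\bT$ have exactly two adjacent chambers in common. So the lemma applies to a triple curve joining two of them.

\section{Proofs of the Theorems}

\subsection{The Flat Case and the Proof of Theorem \ref{bern}}

By the monotonicity formula, all densities of $V$ are at most $\Theta(V)$, and $V$ is a cone about any point where equality holds. Such a cone is a Plateau cone by Lemma \ref{nets}. If $\Theta(V)=1$, equality holds at every point of $E$. If $\Theta(V)=3/2$, it holds along the triple curves provided by Proposition \ref{cones}. It remains to reach a contradiction from the assumption
\be\label{contra}
\Theta(V)=\Theta_{\bT}\,,\qquad\text{and $V$ has no tetrahedral point.}
\ee
Every tangent cone is then a plane or a $\bY$. By Proposition \ref{reg}, $V$ has multiplicity one and $E$ is a smooth minimal surface away from a properly embedded smooth 1-manifold $\Gamma$. Along $\Gamma$, three sheets meet smoothly. We denote by $\vt$ a unit tangent to $\Gamma$, and by $\vn_1,\vn_2,\vn_3$ the outward conormals of the sheets, so that $\sum_i\vn_i=\vec{0}$.

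Stability extends to compactly supported fields $\vU$ on $E$ which are continuous, and smooth on each sheet up to $\Gamma$. Indeed, subtract from $\vU$ a smooth extension of $\vU|_\Gamma$. The difference is Lipschitz and vanishes on $\Gamma$, so it is a $W^{1,2}(E)$-limit of smooth fields supported away from $\Gamma$. The form (\ref{Q}) is continuous in $W^{1,2}(E)$.

\subsubsection{A closed form with a period at infinity}

Fix a small $\eta>0$. By Proposition \ref{cones}, there is $\rho_0$ such that for every $\rho\ge\rho_0$, the set $E/\rho$ is $\eta$-close in $C^1$, on the shell $\{1/4\le|p|\le4\}$, to a tetrahedral cone $\bT_\rho$ with vertex $0$. Let $\vv^{\,a}_j$, $a=1,\dots,4$, be the unit axes of the chambers of $\bT_{2^j\rho_0}$, labelled so that $|\vv^{\,a}_{j+1}-\vv^{\,a}_j|\le C\eta$. Let $L^a$ be the polygonal half-line through the points $2^j\rho_0\vv^{\,a}_j$, $j\ge0$. Along $L^a$ the function $|q|$ is increasing, $\dist(q,E)\ge|q|/2$, and the length of $L^a\cap B_r$ is $\text{O}(r)$.

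The curve $\Gamma$ meets $\partial B_{\rho_0}$ transversally in exactly four points, one near each ray. So $\Gamma\cap\overline{B}_{\rho_0}$ contains an arc joining two of them. By Lemma \ref{wedges}, two of the half-lines, say $L^3$ and $L^4$, lie in the same component of $\R^3\setminus E$. We join them there by a polygonal arc, and obtain a proper oriented line $L$ disjoint from $E$. Let $\alpha$ be the 1-form dual to the Biot--Savart field
\[
\frac{1}{4\pi}\int_L\frac{dq\times(p-q)}{|p-q|^3}\,.
\]
It is smooth and closed on $\R^3\setminus L$, and its periods are the linking numbers with $L$. For $p\in E$ and $q\in L$ we have $|p-q|\ge c\,(1+|p|+|q|)$. Hence $|\alpha|\le C/(1+|p|)$ on $E$, and
\be\label{logen}
\int_{E\cap B_R}|\alpha|^2\le C\log R\qquad\text{for }R\ge2\,.
\ee
For large $\rho$, let $c_\rho\subset E\cap\partial B_\rho$ be the boundary of the curvilinear spherical triangle which meets $L^3$. The line $L$ crosses this triangle exactly once. With a suitable orientation,
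\be\label{period}
\int_{c_\rho}\alpha=1\,.
\ee

\subsubsection{The harmonic representative}

Fix a large $R$. Let $\omega$ be the element of least norm in the $L^2(E\cap B_R)$-closure of the set of forms $\alpha+df$, with $f$ Lipschitz on $E\cap B_R$. It satisfies (\ref{logen}), and it is orthogonal to every such $df$.

By the Poincar\'e inequality, $\omega=\alpha+df$, where $f$ is locally $W^{1,2}$ on each sheet and has a single trace on $\Gamma$. Locally, $\omega=dF$ with $F$ a weak solution of
\be\label{kirch}
\Delta F=0\ \text{ on the sheets}\,,\qquad F_1=F_2=F_3\quad\text{and}\quad\sum_i\partial_{\vn_i}F_i=0\ \text{ on }\Gamma\,.
\ee
By Lemma \ref{trans}, $F$ is smooth on each sheet up to $\Gamma$. In particular, $\omega$ has the same periods as $\alpha$.

Along $\Gamma$, the number $\omega_i(\vt\,)$ does not depend on $i$, and the numbers $a_i=\omega_i(\vn_i)$ add up to zero. The vector
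\[
\vxi_0=\omega(\vt\,)\,\vt+\frac23\sum_ia_i\vn_i
\]
therefore satisfies $\vxi_0\cdot\vn_i=a_i$. Its tangential part on each of the three sheets is the dual vector $\omega^\sharp$. Extend $\vxi_0$ to a smooth field on $B_R$, and on each sheet define
\be\label{xi}
\vxi=\omega^\sharp+(\vxi_0\cdot\vnu)\,\vnu\,,
\ee
where $\vnu$ is either local unit normal. This field equals $\vxi_0$ on $\Gamma$, so it is continuous on $E\cap B_R$. We have $\curl_S\vxi=0$ because $\omega$ is closed. We have $\dv_S\vxi=0$ because $\omega$ is coclosed and the sheets are minimal.

Let $\chi$ be supported in $B_R$, equal to $1$ on $B_{R/2}$, with $|\nabla\chi|\le4/R$. By Lemma \ref{identity} and (\ref{logen}),
\[
\sum_aQ(\ve_a\times\chi\vxi)=\int_E|\nabla^E\chi|^2|\omega|^2\le CR^{-2}\log R\,.
\]
Each term on the left is nonnegative by stability. So for every unit vector $\ve$,
\be\label{small}
0\le Q(\ve\times\chi\vxi)\le CR^{-2}\log R\,.
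\ee

\subsubsection{Blowing down}

Take $R=R_k\to\infty$. The number of disjoint shells $\{\rho/4<|p|<4\rho\}$ with $R_k^{1/4}\le\rho\le R_k^{1/2}$ is comparable to $\log R_k$. By (\ref{logen}), on one of them, say for $\rho=\rho_k$, we have $\int|\omega|^2\le C$.

Let $E_k=E/\rho_k$. Let $\omega_k$ and $\chi_k$ be the pull-backs of $\omega$ and $\chi$, and let $\vxi_k$ be associated with $\omega_k$ as in (\ref{xi}). Periods and $L^2$-norms of 1-forms are invariant under scaling. The bound (\ref{small}) becomes
\be\label{small2}
Q_k(\ve\times\chi_k\vxi_k)\le C\rho_k^2R_k^{-2}\log R_k\longrightarrow0\,,
\ee
where $Q_k$ is the second variation of $E_k$.

Along a subsequence, $E_k$ converges smoothly away from $0$ to a tetrahedral cone, which we call $\bT$. By Lemma \ref{trans}, we may assume that $\omega_k\to\omega_\infty$ smoothly on each sheet in $\mathcal{A}=\{1/2<|p|<2\}$. The extension of $\vxi_0$ in (\ref{xi}) was arbitrary. Near $\Gamma\cap\overline{\mathcal{A}}$ we take it constant on normal discs, multiplied by a fixed cut-off. Then $\vxi_k$ also converges smoothly on each sheet in $\mathcal{A}$. The limit $\vxi_\infty$ is continuous, and its tangential part is $\omega_\infty^\sharp$. The form $\omega_\infty$ is locally the differential of a solution of (\ref{kirch}). By (\ref{period}), one chamber of $\bT$ has the property that
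\be\label{period2}
\text{the period of $\omega_\infty$ on its boundary in $\partial B_r$ is $1$, for all $r\in(1/2,2)$.}
\ee

Let $\vW\in C_c^\infty(\mathcal{A},\R^3)$. Since $Q_k\ge0$, the Cauchy--Schwarz inequality gives
\[
Q_k(\ve\times\chi_k\vxi_k,\vW)^2\le Q_k(\ve\times\chi_k\vxi_k)\,Q_k(\vW)\,.
\]
The last factor is bounded. From (\ref{small2}) we conclude that
\be\label{jacobi}
Q_{\bT}(\ve\times\vxi_\infty,\vW)=0\qquad\text{for all such $\vW$ and all $\ve\in\R^3$.}
\ee

\begin{Lma}\label{const}
The functions $a_i=\omega_\infty(\vn_i)$ are constant along each singular ray of $\bT\cap\mathcal{A}$.
\end{Lma}
\pf Let $\vW$ be supported in a small ball centered on a ray with direction $\vt$. Put $\vnu_i=\vt\times\vn_i$ and $\vU=\ve\times\vxi_\infty$. On a sheet, denote components in the constant frame $(\vt,\vn_i,\vnu_i)$ by subscripts $t,n,\nu$. The polarization of (\ref{Q}) is
\[
\nabla U_\nu\cdot\nabla W_\nu+\partial_n\big(W_n\partial_tU_t-W_t\partial_tU_n\big)-\partial_t\big(W_n\partial_nU_t-W_t\partial_nU_n\big)\,.
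\]
The last two terms integrate to $\int_\Gamma(W_n\partial_tU_t-W_t\partial_tU_n)$. The sum of these integrals over the three sheets is zero, because $\vU$ and $\vW$ are continuous and $\sum_i\vn_i=\vec{0}$.

Choose $\ve\perp\vt$. Then $\vnu_i\times\ve=-(\ve\cdot\vn_i)\,\vt$, so that on the $i$-th sheet
\[
U_\nu=\vxi_\infty\cdot(\vnu_i\times\ve)=-(\ve\cdot\vn_i)\,\partial_tF_i\,.
\]
This function is harmonic, and $\partial_nU_\nu=-(\ve\cdot\vn_i)\,\partial_ta_i$ on the ray. Choose $\vW=\varphi\;\vt\times\ve$, so that $W_\nu=\varphi\,\ve\cdot\vn_i$. Then (\ref{jacobi}) reads
\[
\int_\Gamma\varphi\sum_i(\ve\cdot\vn_i)^2\,\partial_ta_i=0\,.
\]
With $\ve=\vnu_j$, we find $\partial_t(a_i+a_l)=0$ whenever $\{i,j,l\}=\{1,2,3\}$. Hence all $\partial_ta_i$ vanish. \eop

We can now conclude. The chamber in (\ref{period2}) is bounded by three sectors. On them, write $\omega_\infty=dF_j(r,\theta)$, $j=1,2,3$, with $\theta\in[0,\ell]$ increasing along the boundary cycle. Define
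\[
D(r,\theta)=\sum_{j=1}^3\big[F_j(r,\ell-\theta)-F_j(r,\theta)\big]\,,\qquad 1/2<r<2\,.
\]
This function is harmonic in a planar annular sector, and smooth up to $\theta=0$. By (\ref{period2}), $D(r,0)=1$. By Lemma \ref{const}, its normal derivative along $\theta=0$ is a constant $c$. Uniqueness in the Cauchy problem gives
\[
D=1+c\,r\sin\theta\,.
\]
But $D(r,\ell/2)=0$ for every $r\in(1/2,2)$, which is impossible. So (\ref{contra}) cannot hold, and Theorem \ref{bern} is proved. Corollary \ref{david} follows by Proposition \ref{cones}(ii). \eop

\subsubsection{Proof of Corollary \ref{holes}}

Let $\theta_k(p,r)$ be the area ratio of $V_k$ in the geodesic ball of center $p$ and radius $r$. It is nondecreasing in $r$ up to a factor which tends to $1$ as $k\to\infty$. Hence, for $p\in\overline{B}_{1/4}$ and $r\le1/4$, it is at most $\Theta_{\bT}+\text{o}(1)<2$.

Suppose that, along a subsequence, $V_k$ has no tetrahedral point. By Lemma \ref{nets}, its densities in $\overline{B}_{1/4}$ are at most $3/2$. Fix $\theta_*\in(3/2,\Theta_{\bT})$, and let $r_k$ be the infimum of the radii $r\le1/4$ for which $\theta_k(p,r)\ge\theta_*$ at some $p\in\overline{B}_{1/4}$. Monotonicity and compactness give $r_k>0$. Since $V_k\to\bT$, we have $r_k\to0$.

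Choose $p_k$ with $\theta_k(p_k,r)\ge\theta_*$ for some $r\le2r_k$. By monotonicity, any limit point of $p_k$ is a point of $\bT$ of density at least $\theta_*$, so $p_k\to0$. Rescale by $r_k$ about $p_k$. The second variation is continuous under the convergence of the varifolds and of the metrics. A subsequence therefore converges to a stable film in Euclidean space with $\theta_*\le\Theta\le\Theta_{\bT}$, whose area ratios are at most $\theta_*$ in all balls of radius less than $1$. By Theorem \ref{bern} it is a tetrahedral cone. At its vertex all area ratios equal $\Theta_{\bT}>\theta_*$, a contradiction. \eop

\subsection{The Asymptotically Flat Case}

\subsubsection{The end of a film and the proof of Theorem \ref{ends}}

We use the method of Allard and Almgren \cite{AA2}, in which the Jacobi fields of linear growth are absorbed by rotating the cone.

For large $\rho$, the set $E/\rho$ is smoothly close, on $\{1/4\le|p|\le4\}$, to a Plateau cone with vertex $0$. For any nearby cone $\bC$ of the same type, the sheets of $E/\rho$ correspond to the faces of $\bC$. On each sheet consider the height $u(p)=p\cdot\vnu$, where $\vnu$ is the normal of the corresponding face. Let $d(\rho)$ be the minimum over $\bC$ of $\sup|u|$, taken over all sheets and over $1/2\le|p|\le2$. Let $\bC_\rho$ be a minimizer. Then $d(\rho)\to0$. Comparing on overlapping shells, we see that for $\rho\le\rho'\le2\rho$,
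\be\label{drift}
\text{the normals of $\bC_\rho$ and of $\bC_{\rho'}$ differ by at most $C\big(d(\rho)+d(\rho')\big)$.}
\ee

We claim that $d(\rho)=\text{O}(\rho^{-\gamma})$ for every $0<\gamma<\tau$. Suppose not. Choose $\rho_k$ at which the bounded function $d(\rho)\min(\rho,k)^\gamma$ is at least half of its supremum, and put $d_k=d(\rho_k)$. These suprema tend to infinity. Hence $\rho_k\to\infty$, and
\be\label{choice}
\rho_k^{-\tau}=\text{o}(d_k)\,,\qquad d(s\rho_k)\le2d_k\max(1,s^{-\gamma})\quad\text{whenever $s\rho_k$ is large.}
\ee
After a rotation, $\bC_{\rho_k}$ is a fixed cone $\bC$. Let $u^k$ be the heights of the sheets of $E/\rho_k$ over the faces of $\bC$. Summing (\ref{drift}) over dyadic scales, we find on each compact shell, for large $k$,
\be\label{growth}
|u^k|\le Cd_k\,|p|^{1-\gamma}\ \text{ for }|p|\le1\,,\qquad|u^k|\le Cd_k\,|p|(1+\log|p|)\ \text{ for }|p|\ge1\,,
\ee
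with $C$ independent of the shell.

On compact shells the sheets converge smoothly, so interpolation gives $\|u^k\|_{C^3}=\text{O}(d_k^{3/4})$. The rescaled metric differs from the Euclidean one by $\text{O}(\rho_k^{-\tau})$ in every $C^m$. Thus $\Delta u^k=\text{O}(\rho_k^{-\tau})$.

Near a ray of $\bC$, orient the faces by $\vnu_i=\vt\times\vn_i$. Then $\sum_iu^k_i=0$ on the triple curve of $E/\rho_k$. Let $\vn^k_i$ be the conormals along that curve. The derivative of $u^k_i$ in the direction $\vn_i^k$ is $\lambda_i=\vn^k_i\cdot\vnu_i$, and the component of $\vn_i^k$ orthogonal to $\vt$ is $\vn_i+\lambda_i\vnu_i+\text{O}(d_k^{3/2})$. Since $\sum_i\vn_i^k=\text{O}(\rho_k^{-\tau})$, we obtain
\[
\sum_i\lambda_i\vnu_i=\text{O}(d_k^{3/2}+\rho_k^{-\tau})\,.
\]
So the three numbers $\lambda_i$ agree up to that error. All these errors are $\text{o}(d_k)$ in $C^2$.

By Lemma \ref{trans}, a subsequence of $u^k/d_k$ converges in $C^1_{loc}$ to a function $u$ on the faces of $\bC\setminus\{0\}$ which satisfies
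\[
\Delta u=0\,,\qquad\sum_iu_i=0\quad\text{and}\quad\partial_{\vn_1}u_1=\partial_{\vn_2}u_2=\partial_{\vn_3}u_3\ \text{ on the rays.}
\]
Expand $u$ in the eigenfunctions of Lemma \ref{spec}. An eigenvalue $\beta^2>0$ contributes the modes $|p|^{\pm\beta}$, and the eigenvalue $0$ contributes $1$ and $\log|p|$. The bounds (\ref{growth}) leave only the modes $|p|^\beta$ with $1-\gamma\le\beta\le1$. By Lemma \ref{spec}, $u=(\Omega p)\cdot\vnu$ for some antisymmetric matrix $\Omega$. The heights over the cone $\exp(d_k\Omega)\,\bC$ are then $\text{o}(d_k)$ on $\{1/2\le|p|\le2\}$. This contradicts the definition of $d_k$, and proves the claim.

By (\ref{drift}), the cones $\bC_\rho$ converge at the rate $\rho^{-\gamma}$, and the heights over the limit are $\text{O}(|p|^{1-\gamma})$. This bound also locates the triple curves, on which all three heights are small. Since $\gamma<\tau$ is arbitrary, the bounds on the derivatives follow by interpolation. \eop

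\subsubsection{The sign of the mass and the proof of Theorem \ref{mass}}

We compare $E$ with its translates by vectors of a large length $\rho$, and we average over directions. Integrals are taken with respect to Euclidean measure. For a symmetric 2-tensor $w$, let
\[
\mathcal{R}(w)=\partial_i\partial_jw_{ij}-\Delta\tr w
\]
be the linearized scalar curvature. The scalar curvature of $h$ is $\mathcal{R}(b)+\text{O}(|p|^{-2-2\tau})$. So $\mathcal{R}(b)$ is integrable, and by the definition of the mass,
\be\label{adm}
\int_{\R^3}\mathcal{R}(b)=16\pi\,\mathfrak{m}\,.
\ee

\begin{Lma}\label{coneid}
Let $\bC$ be a Plateau cone, and $w$ a smooth symmetric 2-tensor with $\nabla w=\text{\rm O}(|p|^{-1-\tau})$ and $\nabla^2w=\text{\rm O}(|p|^{-2-\tau})$. Then
\[
\int_{\bC}\tr_S\Delta w=-\int_{\bC}\mathcal{R}(w)\,,
\]
where $S$ is the tangent plane of $\bC$.
\end{Lma}
\pf On a face, with tangential indices $\alpha,\beta$ and normal index $\nu$, expanding $\mathcal{R}$ gives
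\[
\tr_S\Delta w+\mathcal{R}(w)=\partial_\alpha\big(\partial_\beta w_{\alpha\beta}+2\,\partial_\nu w_{\alpha\nu}-\partial_\alpha w_{\nu\nu}\big)\,.
\]
There is no flux at infinity. Along a singular ray, in the frame $(\vt,\vn_i,\vnu_i)$, the flux is
\[
\big(\partial_tw_{tn}+\partial_nw_{nn}+\partial_\nu w_{\nu n}\big)+\big(\partial_\nu w_{n\nu}-\partial_nw_{\nu\nu}\big)\,.
\]
The first bracket is $(\dv w)(\vn_i)$. The second is the value on $\vnu_i$ of the covector $\partial_\nu w(\vn_i,\cdot)-\partial_nw(\vnu_i,\cdot)$. This covector is unchanged by rotations of the pair $(\vn_i,\vnu_i)$, so it does not depend on $i$. Since $\sum_i\vn_i=\sum_i\vnu_i=\vec{0}$, the three fluxes cancel. \eop

Let $J(p,S)$ be the ratio of the $h$-area to the Euclidean area on the plane $S$ at $p$. A bar denotes the average over translates, $\bar f(p)=\frac{1}{4\pi\rho^2}\int_{|a|=\rho}f(p+a)$, with $S$ held fixed. We first show that
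\be\label{avg}
\int_E(\bar J-J)\ge0\,.
\ee
The integrand is $\text{O}(\rho^2|p|^{-2-\tau})$ at infinity, so the integral converges. For $R\gg\rho$, let $\chi$ be a logarithmic cut-off, equal to $1$ on $B_R$ and to $0$ outside $B_{R^2}$. Apply (\ref{almgren}) to the diffeomorphism $p\mapsto p+\chi(p)\,a$, and average over $|a|=\rho$. Outside $B_R$, expand the area element in $a$. The linear term averages to zero, and the remainder is at most
\[
C\rho^2\big(|\nabla\chi|^2+|\nabla\chi||p|^{-1-\tau}+|p|^{-2-\tau}\big)\,.
\]
Its integral over $E\setminus B_R$ tends to zero as $R\to\infty$. This proves (\ref{avg}).

Write $J=1+\frac12\tr_Sb+J_2$. Then $J_2$ and its first two derivatives in $p$ decay like $|p|^{-2\tau}$ and its derivatives. For $0<s<2$, the average of $(1+|p+a|)^{-s}$ over $|a|=\rho$ is at most $C\rho^{-s}$. We use this for $|p|\le2\rho$, and Taylor's formula for $|p|\ge2\rho$. It gives
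\be\label{J2}
\int_E|\bar J_2-J_2|\le C\rho^{2-2\tau}=\text{o}(\rho)\,.
\ee
In the same way, $w=\bar b-b$ satisfies
\[
|w|+(1+|p|)|\nabla w|\le C(1+|p|)^{-\tau}\min\big(1,\rho^2|p|^{-2}\big)\,.
\]
Let $\bC$ be the blow-down of $E$, of density $\Theta$. By Proposition \ref{cones}(ii), we may apply Theorem \ref{ends}, and we do so with $1-\tau<\gamma<\tau$. The points of $E$ and the boundaries of its sheets differ from those of $\bC$ by $\text{O}(|p|^{1-\gamma})$. The tangent planes differ by $\text{O}(|p|^{-\gamma})$. Hence
\be\label{EC}
\Big|\int_E\tr_Sw-\int_{\bC}\tr_Sw\Big|\le C\rho^{2-\tau-\gamma}=\text{o}(\rho)\,.
\ee

Finally, let $N_\rho(p)=\frac1{4\pi}\big(\frac1{|p|}-\frac1\rho\big)_+$. Its Laplacian is the normalized measure on $\partial B_\rho$ minus the Dirac mass at $0$. So $w=\Delta(N_\rho*b)$, and Lemma \ref{coneid} gives
\[
\int_{\bC}\tr_Sw=-\int_{\bC}N_\rho*\mathcal{R}(b)=-\rho\int_{\R^3}\mathcal{R}(b)(q)\,\Psi(q/\rho)\,dq\,,\qquad\Psi(q)=\int_{\bC}N_1(p-q)\,d\Hs^2(p)\,.
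\]
The function $\Psi$ is bounded and continuous, and $\Psi(0)=\Theta/4$. By (\ref{adm}) and dominated convergence, the right-hand side is $-4\pi\Theta\,\mathfrak{m}\,\rho+\text{o}(\rho)$. Combining this with (\ref{avg}), (\ref{J2}) and (\ref{EC}), we obtain
\[
0\le-2\pi\Theta\,\mathfrak{m}\,\rho+\text{o}(\rho)\qquad\text{as }\rho\to\infty\,.
\]
Hence $\mathfrak{m}\le0$. \eop

\subsection{Higher Dimensions and the Proof of Theorem \ref{high}}

Let $\vv^{\,1},\dots,\vv^{\,4}$ be the unit axes of the chambers of $\bT$. The $a$-th chamber of $\bC$ is the convex set on which $p\cdot\vv^{\,a}$ is the largest of the four products. Projecting each chamber to its boundary along $-\vv^{\,a}$ defines a Lipschitz retraction $\pi:\R^{n+1}\to\bC$. By monotonicity, $E_k\to\bC$ locally in Hausdorff distance. Fix a small $\delta>0$. For large $k$, the points of the $a$-th chamber which lie in $B_1$ at distance at least $\delta$ from $\bC$ belong to a single component $U^a_k$ of $B_1\setminus E_k$.

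\subsubsection{The chambers are separated}

We claim that the four components $U_k^a$ are distinct for large $k$. Suppose that $U_k^3=U_k^4$ along a subsequence. We will deform $E_k$ into $\bC$ with a hole in one face. Liang \cite{Lia} used a deformation into a part of the cone to discard a particular example.

Let $q$ be the point of norm $1/4$ in the direction $\vv^{\,3}+\vv^{\,4}$. It is interior to the face between the chambers $3$ and $4$. Let $D$ be a small open $n$-ball about $q$ in that face. The line $\lambda$ through $q$ normal to the face meets $\bC$ only at $q$.

The other five faces form a cone, and they meet this face in a cone. So $\bC\setminus\{q\}$ is homotopy equivalent to the sphere $\partial D\cong S^{n-1}$. Its group $H^{n-1}(\,\cdot\,;\mathbb{Z})$ is generated by the class $\kappa$ given by the linking number with $\lambda$.

Since $U^3_k=U^4_k$, we can replace a segment of $\lambda$ around $q$ by a path in $B_1\setminus E_k$. We obtain a proper line $\lambda_k$ which misses $X=E_k\cap\overline{B}_2$ and agrees with $\lambda$ outside $B_1$. Let $A=E_k\cap\partial B_2$. The linking classes of $\lambda$ and $\lambda_k$ agree on $A$. For large $k$, the map $\pi|_A$ is homotopic to the inclusion within $\R^{n+1}\setminus\lambda$. So $(\pi|_A)^*\kappa$ is the restriction to $A$ of the linking class of $\lambda_k$, which is defined on all of $X$.

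The compact set $X$ has finite $\Hs^n$-measure, so its topological dimension is at most $n$. Hopf's extension theorem \cite{HW} states that a map from a closed subset of such a space to $S^{n-1}$ extends as soon as the pull-back of the generator extends in \v{C}ech cohomology. Therefore $\pi|_A$ extends to a continuous map $X\to\bC\setminus\{q\}$.

Approximate this map uniformly by a Lipschitz map equal to $\pi$ near $\partial B_2$, and compose with $\pi$. The result takes values in $\bC$ and still omits $q$. Push $D\setminus\{q\}$ radially onto $\partial D$, and then project radially to $\overline{B}_{2+\eta}$, where $\eta>0$ is fixed. For large $k$ we obtain a Lipschitz map
\[
\psi_k:X\longrightarrow(\bC\cap\overline{B}_{2+\eta})\setminus D
\]
which is equal to $\pi$ near $\partial B_2$. Lemma \ref{transfer} gives
\[
\Hs^n(\bC\cap B_2)\le\Hs^n(\bC\cap B_{2+\eta})-\Hs^n(D)\,.
\]
This is false for small $\eta$, and the claim follows.

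\subsubsection{Slicing}

For large $k$, monotonicity shows that all densities of $E_k$ in $B_1$ are less than $2$. We use Almgren's stratification theorem \cite{Whi}: outside a set of Hausdorff dimension at most $n-3$, which is empty if $n=2$, every point has a tangent cone invariant under an $(n-2)$-dimensional space of translations. By Lemma \ref{nets}, that cone is the product of a Plateau cone with $\R^{n-2}$. By Proposition \ref{reg}, the points of type $\bY$ form a smooth $(n-1)$-manifold $\Gamma_k$.

For almost every $y$, the space $\R^3\times\{y\}$ misses the exceptional set and, by Sard's theorem, is transverse to $\Gamma_k$. Fix such a $y$ with $|y|<1/2$. Suppose that $\overline{B}{}^3_{1/2}\times\{y\}$ contains no point of type $\bT$. Then it meets $\Gamma_k$ in a compact 1-manifold. By the smooth convergence of $E_k$ away from $\{0\}\times\R^{n-2}$, this manifold has exactly four boundary points, one near each ray, once $k$ is large independently of $y$. An arc joins two of them. Lemma \ref{wedges} then shows that two of the $U_k^a$ coincide, which contradicts the claim.

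If an entire minimal set has $\bC$ as a blow-down, we have just found a point of it with density $\Theta_{\bT}$. By monotonicity the set is a cone about that point, and hence a translate of $\bC$. \eop

\appendix
\section{Appendix}

\subsection{Notational Conventions}

Balls $B_r$ are Euclidean and centered at the origin unless otherwise stated. A blow-down is a varifold limit of the rescalings by $1/\rho_k$, with $\rho_k\to\infty$. Sheets are said to converge smoothly if they admit parametrizations, up to their boundary curves, which converge in every $C^m$. The letters $c$ and $C$ denote positive constants which may depend on $h$ and on the surface, but not on $k$, $\rho$, or $R$.

\subsection{Miscellaneous Facts}

\subsubsection{Regularity}

\begin{Prop}\label{reg}
Let $h_k$ be metrics on an open set $U\subset\R^{n+1}$ which converge smoothly to the Euclidean metric. Let $V_k$ be integral $n$-varifolds, stationary for $h_k$, which converge in $U$ to a hyperplane or to $\bY\times\R^{n-2}$, with multiplicity one. Then on compact subsets, for large $k$, $V_k$ has multiplicity one. Its support consists of one smooth sheet, respectively of three sheets which are smooth up to a common boundary along which they meet at $120^\circ$. The sheets converge smoothly.
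\end{Prop}

This combines known results. The $C^{1,\alpha}$ statement is due to Allard \cite{All} for the hyperplane, and to Simon \cite{Sim} for the triple junction. See \cite{CES} for the version with bounded mean curvature in any codimension, which covers Riemannian metrics. The hodograph transform of Kinderlehrer, Nirenberg and Spruck \cite{KNS} turns the three sheets into a solution of a coercive elliptic boundary problem, and Schauder estimates give the higher derivatives.

\begin{Lma}\label{trans}
Consider three smooth sheets with a common boundary curve $\Gamma$, and a fixed subspace $\mathcal{S}\subset\R^3$. Let $u=(u_1,u_2,u_3)\in W^{1,2}$ be a weak solution of
\[
\Delta u_i=f_i\,,\qquad u\in\mathcal{S}\quad\text{and}\quad(\partial_{\vn_i}u_i)_i-g\in\mathcal{S}^\perp\ \text{ on }\Gamma\,.
\]
Then for each $m\ge0$, on compact subsets of the sheets, $\Gamma$ included,
\[
\|u\|_{W^{m+2,2}}\le C\big(\|u\|_{L^2}+\|f\|_{W^{m,2}}+\|g\|_{W^{m+1,2}(\Gamma)}\big)\,.
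\]
The constant is uniform along a smoothly convergent sequence of sheets.
\end{Lma}
\pf Parametrize the sheets by a half-disc, with the same parametrization of $\Gamma$. The problem is the Euler--Lagrange equation of a coercive quadratic functional with smooth coefficients, on the space of functions with trace in $\mathcal{S}$. This space is invariant under cut-offs and tangential translations. As for the Neumann problem, difference quotients control the tangential derivatives, and the equation controls the others. \eop

We use this lemma with $\mathcal{S}=\R(1,1,1)$ and with its orthogonal complement.

\subsubsection{Geodesic nets}

\begin{Lma}\label{nets}
A nonzero stationary integral 2-dimensional cone in $\R^3$ of density less than $2$ is a Plateau cone of multiplicity one.
\end{Lma}
\pf The link is a finite geodesic net \cite{AA} of length $L<4\pi$. By monotonicity all densities are less than $2$. So edges have multiplicity one, and they meet in threes at $120^\circ$. If there is no vertex, the net is a great circle. Otherwise the faces are convex polygons, and a face with $j$ sides has area $2\pi-j\pi/3$. If one face is a digon, convexity forces its neighbors to be digons, and the cone is $\bY$.

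Suppose then that $j\in\{3,4,5\}$ for all faces. A triangle has area $\pi$ and perimeter $3\ell>1.82\,\pi$. By the spherical isoperimetric inequality, the ratio of perimeter to area is at least $\sqrt5$ for a quadrilateral, and at least $\sqrt{11}$ for a pentagon. With at most two triangles, $2L\ge\pi(3.64+2\sqrt5)>8\pi$. With three triangles, the remaining area $\pi$ contains a pentagon, and $2L\ge\pi(5.46+\frac23\sqrt5+\frac13\sqrt{11})>8\pi$. So there are four triangles, and the cone is $\bT$. \eop

\begin{Lma}\label{spec}
On the link of a Plateau cone, consider the self-adjoint problem $-u''=\beta^2u$ for normal displacements. The conditions at each vertex are that $\sum_iu_i=0$ and that the three outward derivatives agree. There is no eigenvalue with $0<\beta<1$. The eigenfunctions with $\beta=1$ are induced by rotations.
\end{Lma}
\pf This is clear for a circle. Otherwise, let $\beta>0$ and let $v=u'$, where the direction of each edge and its normal are matched by the orientation of the sphere. Then $v$ is a continuous function on the net. It satisfies $-v''=\beta^2v$, its outward derivatives add up to zero at each vertex, and it determines $u$.

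Let $l$ be the common length of the edges. If $\sin\beta l\ne0$, the values of $v$ at the vertices determine $v$. They form an eigenvector of the adjacency matrix, with eigenvalue $3\cos\beta l$.

For $\bT$, we have $l=\ell<\pi$, and the adjacency eigenvalues are $3$ and $-1$, the latter with multiplicity three. So the only value in $(0,1]$ is $\beta=1$, with multiplicity three. For $\bY$, we have $l=\pi$, and the adjacency eigenvalues are $\pm3$, which excludes $0<\beta<1$. For $\beta=1$ we find $v_i=a\cos\theta+b_i\sin\theta$ with $\sum_ib_i=0$, again a space of dimension three. In both cases the rotations already supply three independent eigenfunctions. \eop

\end{document}
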